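\documentclass{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,esint,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Eigenvalues on forms under a lower Ricci bound]{Eigenvalues of the Hodge Laplacian under a lower Ricci bound: Weyl-type upper bounds and related results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hodge Laplacian on a closed Riemannian manifold with Ricci curvature bounded from below. In every degree we prove upper bounds for the eigenvalues which are compatible with Weyl's law and involve only the Ricci bound, the volume and the diameter. For orientable manifolds with non-negative Ricci curvature these bounds are optimal up to a dimensional factor. Under non-negative Ricci curvature we also bound the geometric mean of the $j$-th eigenvalues over all degrees in terms of $j$ and the volume alone. Similar estimates are obtained for the rough Laplacian and for the Dirac operator.
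\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$, with volume $|M|$ and diameter $D$, and let $1\leq p\leq n$. This paper is concerned with the eigenvalue problem for the Hodge Laplacian on exact $p$-forms:
\begin{equation}\label{problem}
dd^*\alpha=\lambda\alpha,\qquad \alpha\in d\Omega^{p-1}(M).
\end{equation}
We list its eigenvalues, with multiplicity, as
$$
0<\lambda_{1,p}\leq\lambda_{2,p}\leq\cdots\leq\lambda_{j,p}\leq\cdots\nearrow+\infty .
$$
Nothing is lost by the restriction to exact forms. The $\lambda_{j,1}$ are the positive eigenvalues of the Laplacian on functions, and the positive spectrum on all $p$-forms consists of the $\lambda_{j,p}$ and, if $p<n$, of the $\lambda_{j,p+1}$. Weyl's law reads
\begin{equation}\label{weyl}
\lambda_{j,p}\sim W_{n,p}\left(\frac{j}{|M|}\right)^{\frac 2n}\qquad{\rm as\ }j\rightarrow+\infty,
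\end{equation}
with $W_{n,p}>0$ depending only on $n$ and $p$.

For functions, a lower bound $\Ric\geq-(n-1)\kappa^2$, $\kappa\geq0$, is enough to control the whole spectrum from above. Cheng \cite{cheng} obtained bounds in terms of $\kappa$ and $D$, and Buser \cite{buser} proved that
\begin{equation}\label{buser}
\lambda_{j,1}\leq C_n\left(\frac{j}{|M|}\right)^{\frac 2n}+\frac{(n-1)^2}{4}\kappa^2 .
\end{equation}
See \cite{colbois_maerten} for the Neumann problem on domains. In \eqref{buser} the first term has the form prescribed by \eqref{weyl}, and the curvature enters through a separate summand.

For forms of general degree, the known results require more. Dodziuk \cite{dodziuk} extended Cheng's theorem under two-sided curvature bounds and a lower bound on the injectivity radius. Lott \cite[Theorem 1.3]{lott} proved that if the \emph{sectional} curvature is at least $K$ and $|M|\geq v$, then the $j$-th positive eigenvalue on $p$-forms is at most
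\begin{equation}\label{lott}
C(n,KD^2,vD^{-n})\,\frac{j^{2/n}}{D^2}.
\end{equation}
His proof goes by contradiction and gives no information on the function $C$. He remarked that one would not expect a lower Ricci bound to control the eigenvalues on $p$-forms for $p\notin\{0,1,n-1,n\}$. Honda \cite{honda} bounded the eigenvalues of the rough Laplacian on non-collapsed manifolds with bounded diameter and a two-sided Ricci bound. More recently, upper bounds for the Hodge Laplacian were given in \cite{bm,bmt} under lower bounds on both the Ricci curvature and the injectivity radius. Bhattacharya and Maity \cite[\S\,1]{bm} raise the problem of replacing the injectivity radius by the volume.

The first purpose of this paper is to solve this problem, and to find the correct dependence on the volume. Assuming only $\Ric\geq-(n-1)\kappa^2$, we prove that for all $j$ and $p$
\begin{equation}\label{intro_main}
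\lambda_{j,p}\leq A_n\left(\frac{j}{|M|}\right)^{\frac 2n}+B_n\left(\frac{e^{(n-1)\kappa D}D^{p-1}}{|M|}\right)^{\frac{2}{n-p+1}},
\end{equation}
where $A_n,B_n$ depend only on the dimension (see Theorem \ref{main} and Corollary \ref{cor_diam}). In particular \eqref{lott} holds under a lower Ricci bound. Theorem \ref{main} is in fact stated in terms of a covering of $M$ by balls, and gives bounds which are independent of the diameter when balls of a fixed radius are non-collapsed.

The second term in \eqref{intro_main} cannot be dropped, even when $\kappa=0$. It has been known since \cite{gentile} that the volume alone does not control the eigenvalues on forms. For $2\leq p\leq\frac{n+1}{2}$, products of a small sphere and a torus satisfy the reverse of \eqref{intro_main}, with $\kappa=0$ and other dimensional constants, simultaneously for all $j$ and all small volumes (see Theorem \ref{examples}). On orientable manifolds the higher degrees reduce to the lower ones by Hodge duality.

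Our second purpose is to show that \eqref{buser} does survive when all the degrees are taken together. If $\Ric\geq0$, then
\begin{equation}\label{intro_product}
\left(\lambda_{j,1}\lambda_{j,2}\cdots\lambda_{j,n}\right)^{\frac1n}\leq A_n\left(\frac{j}{|M|}\right)^{\frac2n}
\end{equation}
for all $j$ (see Theorem \ref{product}). Both \eqref{intro_main} and \eqref{intro_product} also hold for the rough Laplacian on forms. Moreover, we obtain a counterpart of Lott's estimate for collapsed manifolds (see Theorem \ref{split}) and an estimate for the Dirac operator (see Theorem \ref{dirac}).

The method originates in the work of Colbois and Provenzano \cite{cp} on the biharmonic operator. There, test functions with controlled second derivatives are needed. They are obtained from cut-off functions with bounded Laplacian, placed on the disjoint pieces of a metric decomposition, and Bochner's formula converts the bound on the Laplacian into an integral bound on the Hessian. We apply this idea to the forms
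$$
du_1\wedge\cdots\wedge du_p ,
$$
where the $u_a$ are built from such cut-off functions. The covariant derivative of this form is controlled by the Hessians of the $u_a$. Hence only the Ricci tensor is involved, and the curvature term of the Weitzenb\"ock formula on $p$-forms never appears.

The difficulty lies in the denominator of the Rayleigh quotient: the differentials $du_a$ must be independent, quantitatively, on many disjoint balls. We construct them one at a time. Given $m$ functions, we go down to the largest scale at which they fail to separate two points, and we show that a cut-off function at this scale supplies a new direction.

An induction of this kind goes back to the rescaling theorem of Kapovitch and Wilking \cite{kw}, see also \cite{jansen}. The closest precedent is the rank improvement used by Antonelli \cite[\S\,4]{antonelli} to prove Gromov's conjecture on volume growth. We take from these works the selection of good points by a maximal function, the critical scale and the packing argument. Exterior products of gradients are used in \cite{antonelli}, and in the heat kernel approach of \cite{koirala,kong_zhu}, to exploit positive scalar or intermediate curvature. Those papers bound volumes, and for this a single ball of high rank is enough in \cite{antonelli}. To reach all the eigenvalues we have to count such balls, in every rank and at every scale, which is done in Theorem \ref{decomposition}. Furthermore, our inductive step uses neither harmonic splitting maps nor limit spaces, so the constants in \eqref{intro_main} and \eqref{intro_product} could be computed.

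Section \ref{pre} fixes the notation and collects the facts from comparison geometry that we need. Section \ref{forms} contains the construction of the test forms. In Section \ref{few} we examine the examples which determine the shape of the estimates. In Section \ref{bounds} we prove the decomposition theorem and deduce the upper bounds.

\section{Preliminaries and notation}\label{pre}

Throughout, $(M,g)$ is a complete connected smooth Riemannian manifold of dimension $n\geq2$, without boundary, such that
$$
\Ric\geq-(n-1)\kappa^2,\qquad\kappa\geq0 .
$$
It is assumed to be closed whenever eigenvalues are mentioned. We write $|E|$ for the measure of a subset of $M$ or of $\R^m$, $\fint_E$ for the mean value over $E$, and $\nabla^2$ for the Hessian. The letters $c,C$ denote positive constants which may change from line to line and depend only on $n$, unless further parameters are indicated. The index $j$ is a positive integer.

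A ball $B=B(x,\rho)$ is open and comes with a given center and radius; the radius may exceed the diameter of $M$. We set $tB=B(x,t\rho)$, and we call $B$ \emph{admissible} if $\kappa\rho\leq1$. By the Bishop--Gromov theorem,
\begin{equation}\label{bg}
|B(x,t)|\leq Ct^n,\qquad |B(x,t)|\leq C\left(\frac ts\right)^n|B(x,s)|,\qquad{\rm if\ }0<s\leq t,\ \ \kappa t\leq5 .
\end{equation}

Forms are normed so that the exterior products of the elements of an orthonormal coframe are orthonormal. Then $|\xi\wedge\alpha|\leq|\xi||\alpha|$ for a $1$-form $\xi$, $|\iota_X\alpha|\leq|X||\alpha|$, and $|d^*\alpha|^2\leq n|\nabla\alpha|^2$. We denote by $0\leq\eta_{1,p}\leq\eta_{2,p}\leq\cdots$ the eigenvalues of the rough Laplacian $\nabla^*\nabla$ on $p$-forms. The min-max principle gives
\begin{equation}\label{minmax}
\lambda_{j,p}=\min_{\substack{U\subset d\Omega^{p-1}(M)\\ \dim U=j}}\ \max_{0\ne\alpha\in U}\frac{\int_M|d^*\alpha|^2dv}{\int_M|\alpha|^2dv},\qquad
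\eta_{j,p}=\min_{\substack{U\subset \Omega^{p}(M)\\ \dim U=j}}\ \max_{0\ne\alpha\in U}\frac{\int_M|\nabla\alpha|^2dv}{\int_M|\alpha|^2dv}.
\end{equation}
To treat both operators at once we set
\begin{equation}\label{Lambda}
\Lambda_{j,p}:=\max_{1\leq q\leq p}\max\{\lambda_{j,q},\eta_{j,q}\}.
\end{equation}
This number is positive and non-decreasing in $p$.

We need two results of Cheeger and Colding. The first one follows from \cite[Theorem 6.33]{cc} by rescaling the metric.

\begin{thm}\label{cutoff}
For every admissible ball $B=B(x,t)$ there exists $\phi\in C_c^\infty(B)$ with $0\leq\phi\leq1$, $\phi=1$ on $\frac12B$, $|\nabla\phi|\leq C/t$ and $|\Delta\phi|\leq C/t^2$.
\end{thm}

We call $\phi$ a cut-off function of $B$. As in \cite[\S\,5.3]{cp}, we integrate Bochner's formula and find
\begin{equation}\label{bochner}
\int_M|\nabla^2\phi|^2dv=\int_M\left((\Delta\phi)^2-\Ric(\nabla\phi,\nabla\phi)\right)dv\leq\frac{C|B|}{t^4}.
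\end{equation}

The second result is the segment inequality \cite[Theorem 2.11]{cc}. Here $\gamma_{yz}$ denotes the minimizing geodesic from $y$ to $z$, which is unique for almost every pair $(y,z)$. Integrals along curves are taken with respect to arc length.

\begin{thm}\label{segment}
Let $B=B(x,t)$ be admissible, let $E_1,E_2\subset B$ be open and let $F\geq0$ be continuous. Then
$$
\int_{E_1}\int_{E_2}\left(\int_{\gamma_{yz}}F\right)dv(z)\,dv(y)\leq Ct\left(|E_1|+|E_2|\right)\int_{2B}F\,dv .
$$
\end{thm}

Finally, for a smooth map $u=(u_1,\dots,u_m)$ with values in $\R^m$ we write
$$
\alpha_u:=du_1\wedge\cdots\wedge du_m,\qquad J_u:=|\alpha_u|,\qquad h_u:=\sum_{a=1}^m|\nabla^2u_a| .
$$
For $m=0$ the map $u$ is constant, $\alpha_u=J_u=1$ and $h_u=0$. If $|\nabla u_a|\leq1$ for all $a$, the Leibniz rule gives
\begin{equation}\label{leibniz}
J_u\leq1,\qquad|\nabla\alpha_u|\leq h_u,\qquad|\iota_X\alpha_u|\leq\sum_{a=1}^m|du_a(X)| .
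\end{equation}

\section{Test forms built from cut-off functions}\label{forms}

In Subsection \ref{sub_def} we single out the balls which carry a good test form of degree $m$. In Subsection \ref{sub_rank} we show how such a ball produces smaller ones, with test forms of degree $m$ or $m+1$.

\subsection{Balls of rank $m$ and the Rayleigh quotient}\label{sub_def}

\begin{defn}
Let $B$ be an admissible ball of radius $\rho$. We denote by $\mathcal F(B)$ the set of all $f\in C_c^\infty(\frac12B)$ such that
$$
|\nabla f|\leq1\qquad{\rm and}\qquad\int_M|\nabla^2f|^2dv\leq\frac{|B|}{\rho^2}.
$$
For $0\leq m\leq n$ and $0<\delta\leq1$, we say that $B$ is an \emph{$(m,\delta)$-ball} if there exists $u\in\mathcal F(B)^m$ with $\fint_BJ_u\,dv\geq\delta$. We refer to $m$ as the rank.
\end{defn}

Every admissible ball is a $(0,1)$-ball. Removing a component of $u$ does not decrease $J_u$. Hence an $(m,\delta)$-ball is also an $(m',\delta')$-ball for all $m'\leq m$ and $\delta'\leq\delta$. Note that for $u\in\mathcal F(B)^m$
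\begin{equation}\label{hbound}
\int_Mh_u^2\,dv\leq\frac{n^2|B|}{\rho^2},\qquad\int_Mh_u\,dv\leq\frac{n|B|}{\rho}.
\end{equation}

\begin{lem}\label{rayleigh}
Let $M$ be closed and let $1\leq p\leq n$. If $M$ contains $j$ pairwise disjoint $(p,\delta)$-balls of radius $r$, then $\Lambda_{j,p}\leq n^3\delta^{-2}r^{-2}$.
\end{lem}

\begin{proof}
Let $1\leq q\leq p$. For each of these balls $B$, choose $u\in\mathcal F(B)^q$ with $\fint_BJ_u\,dv\geq\delta$. The form $\alpha_u=d(u_1\,du_2\wedge\cdots\wedge du_q)$ is exact and supported in $B$. By the Cauchy--Schwarz inequality, $\int_M|\alpha_u|^2dv\geq\delta^2|B|$. By \eqref{leibniz} and \eqref{hbound},
$$
\int_M|d^*\alpha_u|^2dv\leq n\int_M|\nabla\alpha_u|^2dv\leq\frac{n^3|B|}{r^2}.
$$
The $j$ forms obtained in this way have disjoint supports, so \eqref{minmax} gives the bound for $\lambda_{j,q}$ and for $\eta_{j,q}$.
\end{proof}

The condition on the support can always be arranged afterwards.

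\begin{lem}\label{localize}
Let $B=B(x,s)$ be admissible and let $f=(f_1,\dots,f_m)$, $1\leq m\leq n$, be smooth on $B$. Assume that for all $a$
$$
|\nabla f_a|\leq1,\qquad\fint_B|\nabla^2f_a|^2dv\leq\frac1{s^2},\qquad{\rm and}\qquad\fint_{\frac14B}J_f\,dv\geq\delta>0 .
$$
Then $B$ is an $(m,c\delta)$-ball.
\end{lem}

\begin{proof}
Let $\phi$ be a cut-off function of $\frac12B$, and set $v_a=\phi\,(f_a-f_a(x))$. Since $|f_a-f_a(x)|\leq s$ on $B$, we have
$$
|\nabla v_a|\leq1+s|\nabla\phi|,\qquad|\nabla^2v_a|\leq|\nabla^2f_a|+2|\nabla\phi|+s|\nabla^2\phi| .
$$
By Theorem \ref{cutoff} and \eqref{bochner}, $u_a:=cv_a$ belongs to $\mathcal F(B)$ for a suitable $c$. On $\frac14B$ we have $J_u=c^mJ_f$, and we conclude by \eqref{bg}.
\end{proof}

\subsection{Subdividing a ball and raising the rank}\label{sub_rank}

The following two theorems are the main results of this section.

\begin{thm}\label{subdivide}
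Let $1\leq m\leq n$ and $0<\delta\leq1$. There exists $c=c(n,\delta)\in(0,1]$ with the following property. If $B$ is an $(m,\delta)$-ball of radius $\rho$ and $0<r\leq c\rho$, then $B$ contains at least $c(\rho/r)^m$ pairwise disjoint $(m,c)$-balls of radius $r$.
\end{thm}

\begin{thm}\label{raise}
Let $0\leq m\leq n-1$ and $0<\delta\leq1$. There exists $c=c(n,\delta)\in(0,1]$ with the following property. Every $(m,\delta)$-ball $B$ of radius $\rho$ contains a finite or countable family of pairwise disjoint $(m+1,c)$-balls $B_i=B(x_i,s_i)$ such that
\begin{equation}\label{raise_ineq}
\sum_i|B_i|\geq c|B|\qquad{\rm and}\qquad\sum_is_i^m\leq\frac{\rho^m}{c}.
\end{equation}
\end{thm}

They rest on three lemmas, which are proved at the end of the subsection. We measure how far $J_u$ is from being constant, and $du$ from being parallel, by
$$
e_u(x,s):=s\left(\fint_{B(x,s)}h_u^2\,dv\right)^{\frac12}+\fint_{B(x,s)}|J_u-J_u(x)|\,dv .
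$$
The first lemma provides many points at which this quantity is small on all small scales.

\begin{lem}\label{good}
Let $B$ be an admissible ball of radius $\rho$, let $1\leq m\leq n$, and let $u\in\mathcal F(B)^m$ satisfy $\fint_BJ_u\,dv\geq\delta>0$. Then there exists a compact set $G\subset\frac12B$ with $|G|\geq\frac\delta4|B|$ such that
$$
J_u(x)\geq\frac\delta2\qquad{\rm and}\qquad e_u(x,s)\leq C(n,\delta)\frac s\rho
$$
for all $x\in G$ and $0<s\leq\rho/2$.
\end{lem}

The second lemma prevents the image of $u$ from concentrating on a small set.

\begin{lem}\label{push}
Let $B$ be an admissible ball of radius $\rho$, let $1\leq m\leq n$, and let $u\in\mathcal F(B)^m$. Then for every open set $E\subset\R^m$
$$
\int_{u^{-1}(E)}J_u^2\,dv\leq C\,\frac{|E|^{\frac1m}}{\rho}\,|B| .
$$
\end{lem}

The third lemma produces a new direction from two points which $u$ almost identifies.

\begin{lem}\label{new}
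For every $0<\sigma\leq1$ there exist $\beta,\varepsilon,\delta'\in(0,1]$, depending only on $n$ and $\sigma$, with the following property. Let $0\leq m\leq n-1$, let $u:M\to\R^m$ be smooth with $|\nabla u_a|\leq1$, and let $B=B(x,s)$ be admissible. Assume that $J_u(x)\geq\sigma$, that $e_u(x,s)\leq\varepsilon$, and that there is a point $y$ with
$$
\dist(x,y)=\frac s{16},\qquad|u(x)-u(y)|\leq\beta\,\dist(x,y).
$$
Then $B$ is an $(m+1,\delta')$-ball.
\end{lem}

\begin{proof}[Proof of Theorem \ref{subdivide}]
Take $u\in\mathcal F(B)^m$ with $\fint_BJ_u\,dv\geq\delta$, and let $G$ be given by Lemma \ref{good}. Choose $\theta=\theta(n,\delta)\leq\frac12$ so that $e_u(x,s)\leq\delta/4$ for $x\in G$ and $s\leq\theta\rho$. Let $r\leq\theta\rho$ and $x\in G$. Then $B(x,r)\subset B$,
$$
\fint_{B(x,r)}h_u^2\,dv\leq\frac1{r^2}\qquad{\rm and}\qquad\fint_{B(x,r/4)}J_u\,dv\geq\frac\delta2-\frac\delta4=\frac\delta4 .
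$$
By Lemma \ref{localize}, $B(x,r)$ is an $(m,c\delta)$-ball.

Let $x_1,\dots,x_k$ be a maximal family of points of $G$ with mutual distances at least $2r$. The balls $B(x_i,r)$ are pairwise disjoint and the balls $B(x_i,2r)$ cover $G$. Hence $u(G)$ is contained in a union of $k$ open cubes of side $4r$. Lemma \ref{push} gives
$$
\frac{\delta^3}{16}|B|\leq\int_GJ_u^2\,dv\leq C\,\frac{k^{\frac1m}r}{\rho}|B| ,
$$
that is, $k\geq c(n,\delta)(\rho/r)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{raise}]
Assume first that $m=0$ and $B=B(x,\rho)$. Let $s=\min\{\rho,{\rm diam}\,M\}$. Then $|B(x,s)|=|B|$, and there is a point at distance $s/16$ from $x$. By Lemma \ref{new} with $m=0$ and $\sigma=1$, the single ball $B(x,s)$ has the required properties.

Let now $m\geq1$, and let $u$ and $G$ be as in the previous proof. Let $\beta,\varepsilon,\delta'$ be given by Lemma \ref{new} with $\sigma=\delta/2$. Choose $\theta=\theta(n,\delta)\leq\frac12$ so that $e_u(x,s)\leq\varepsilon$ for $x\in G$ and $s\leq\theta\rho$. By \eqref{bg}, $G$ is covered by at most $C\theta^{-n}$ balls of radius $\theta\rho/32$. Hence there is a measurable set $G'\subset G$ with
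$$
{\rm diam}\,G'\leq\frac{\theta\rho}{16},\qquad|G'|\geq c(n,\delta)|B| .
$$

\noindent{\bf Step 1 (choice of the scale).} For $x\in G'$ we define
\begin{equation}\label{scale}
t(x):=\max\left\{\dist(x,y):\ y\in M,\ \dist(x,y)\leq\frac{\theta\rho}{16},\ |u(x)-u(y)|\leq\beta\,\dist(x,y)\right\}.
\end{equation}
The maximum exists, since the points $y$ in question form a compact set containing $x$. It is positive. Indeed $m<n$, so $du$ has a non-trivial kernel at $x$, and along a geodesic tangent to this kernel we have $|u(x)-u(y)|=o(\dist(x,y))$. Set $s(x)=16t(x)\leq\theta\rho$. The ball $B(x,s(x))$ is contained in $B$, and by Lemma \ref{new} it is an $(m+1,\delta')$-ball.

\noindent{\bf Step 2 (covering).} By Vitali's lemma there are at most countably many points $x_i\in G'$ such that the balls $B_i=B(x_i,s_i)$, $s_i=s(x_i)$, are pairwise disjoint and the balls $5B_i$ cover $G'$. By \eqref{bg} we have $|G'|\leq C\sum_i|B_i|$. This proves the first inequality in \eqref{raise_ineq}.

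\noindent{\bf Step 3 (packing).} Let $i\ne k$. Since $B_i$ and $B_k$ are disjoint,
$$
t(x_i)<\max\{s_i,s_k\}\leq\dist(x_i,x_k)\leq\frac{\theta\rho}{16}.
$$
By the maximality in \eqref{scale},
$$
|u(x_i)-u(x_k)|>\beta\,\dist(x_i,x_k)\geq\frac\beta2(s_i+s_k).
$$
Hence the Euclidean balls with centers $u(x_i)$ and radii $\beta s_i/2$ are pairwise disjoint. They all lie in a ball of $\R^m$ of radius $(\sqrt m+1)\rho$. Comparing volumes we obtain $\sum_is_i^m\leq C\beta^{-m}\rho^m$, which is the second inequality in \eqref{raise_ineq}.
\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{good}]
Since $J_u\leq1$, the compact set $\{J_u\geq\delta/2\}\subset\frac12B$ has measure at least $\frac\delta2|B|$. Consider the lower semicontinuous function
$$
H(x):=\sup_{0<s\leq\rho}\fint_{B(x,s)}h_u^2\,dv .
$$
Vitali's lemma, \eqref{bg} and \eqref{hbound} give $|\{H>L^2\rho^{-2}\}|\leq CL^{-2}|B|$ for all $L>0$. We fix $L=L(n,\delta)$ with $CL^{-2}\leq\delta/4$, and we set
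$$
G:=\{J_u\geq\delta/2\}\cap\{H\leq L^2\rho^{-2}\}.
$$
Then $G$ is compact and $|G|\geq\frac\delta4|B|$.

Let $x\in G$ and $s\leq\rho/2$. The first term of $e_u(x,s)$ is at most $Ls/\rho$. To estimate the second one, let $B_k=B(x,2^{-k}s)$ and $a_k=\fint_{B_k}J_u\,dv$ for $k\geq0$. By \eqref{leibniz} we have $|J_u(y)-J_u(z)|\leq\int_{\gamma_{yz}}h_u$. Thus Theorem \ref{segment} with $E_1=E_2=B_k$ and \eqref{bg} give
$$
\fint_{B_k}|J_u-a_k|\,dv\leq C2^{-k}s\fint_{2B_k}h_u\,dv\leq C2^{-k}\frac{Ls}{\rho}.
$$
Using \eqref{bg} again, we get $|a_{k+1}-a_k|\leq C2^{-k}Ls/\rho$. Since $a_k\to J_u(x)$, summation yields $|a_0-J_u(x)|\leq CLs/\rho$. Together with the case $k=0$ of the last displayed inequality, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{push}]
We use an integration by parts which is familiar from Malliavin calculus. The matrix $\Gamma=(\langle\nabla u_a,\nabla u_b\rangle)$ has determinant $J_u^2$. Let $\Gamma^{ab}$ be its cofactors, with $\Gamma^{11}=1$ if $m=1$, and let $X_a=\sum_b\Gamma^{ab}\nabla u_b$. These vector fields are smooth and compactly supported. They satisfy
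$$
du_b(X_a)=\delta_{ab}J_u^2\qquad{\rm and}\qquad|{\rm div}X_a|\leq Ch_u ,
$$
because the cofactors are polynomials in the entries of $\Gamma$ and $|\nabla u_b|\leq1$.

Let $\mu$ be the image under $u$ of the measure $J_u^2\,dv$. It is finite and has compact support. For $\zeta\in C_c^\infty(\R^m)$ we have, by \eqref{hbound},
$$
\left|\int_{\R^m}\partial_a\zeta\,d\mu\right|=\left|\int_MX_a(\zeta\circ u)\,dv\right|=\left|\int_M(\zeta\circ u)\,{\rm div}X_a\,dv\right|\leq\frac{C|B|}{\rho}\|\zeta\|_{\infty}.
$$
Therefore the standard mollifications $\mu_t\in C_c^\infty(\R^m)$ of $\mu$ satisfy $\|\nabla\mu_t\|_{L^1}\leq C|B|/\rho$. By the Sobolev inequality, $\|\mu_t\|_{L^{m/(m-1)}}\leq C|B|/\rho$, where the exponent is $\infty$ if $m=1$. Since $E$ is open, H\"older's inequality gives
$$
\mu(E)\leq\liminf_{t\to0}\int_E\mu_t\leq C|E|^{\frac1m}\frac{|B|}{\rho},
$$
as claimed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{new}]
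Let $t=s/16$ and let $\phi$ be a cut-off function of $B(x,t/2)$. By Theorem \ref{cutoff} and \eqref{bochner}, there is $c_0=c_0(n)\in(0,1]$ such that $w:=c_0t\phi$ satisfies
\begin{equation}\label{w}
|\nabla w|\leq1,\qquad\fint_B|\nabla^2w|^2dv\leq\frac1{s^2}.
\end{equation}
We set $\beta=\frac{\sigma c_0}{6n}\leq\frac1{12}$, $E_1=B(x,\beta t)$ and $E_2=B(y,\beta t)$. Then $w=c_0t$ on $E_1$, $w=0$ on $E_2$, and both sets lie in $B(x,2t)$.

\noindent{\bf Step 1 (along one geodesic).} Let $\gamma:[0,\ell]\to M$ be a minimizing geodesic with unit speed from a point of $E_1$ to a point of $E_2$, so that $0<\ell\leq2t$. A prime denotes the derivative along $\gamma$. The values of $u_a$ at the two endpoints differ by at most $3\beta t$, so $|u_a'|\leq3\beta t/\ell$ at some point of $\gamma$. Since $|u_a''|\leq|\nabla^2u_a|$, it follows that
\begin{equation}\label{slow}
\sum_{a=1}^m\int_\gamma|u_a'|\leq3n\beta t+2t\int_\gamma h_u=\frac{\sigma c_0t}{2}+2t\int_\gamma h_u .
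\end{equation}
On the other hand, $\int_\gamma|w'|\geq c_0t$. From the identity
$$
\iota_{\gamma'}(dw\wedge\alpha_u)=w'\alpha_u-dw\wedge\iota_{\gamma'}\alpha_u
$$
and from \eqref{leibniz} and \eqref{w} we obtain, at every point of $\gamma$,
$$
|dw\wedge\alpha_u|\geq|w'|J_u-\sum_{a=1}^m|u_a'|\geq\sigma|w'|-|J_u-J_u(x)|-\sum_{a=1}^m|u_a'| .
$$
We integrate this inequality and use \eqref{slow}. The result is
$$
\int_\gamma F\geq\frac{\sigma c_0t}{2},\qquad{\rm where}\quad F:=|dw\wedge\alpha_u|+|J_u-J_u(x)|+2t\,h_u .
$$

\noindent{\bf Step 2 (averaging).} We apply Theorem \ref{segment} in $B(x,2t)$, whose double is $\frac14B$. By \eqref{bg} we have $|E_1|,|E_2|\geq c\beta^n|B|$. Therefore
$$
\int_{\frac14B}F\,dv\geq c\sigma\frac{|E_1||E_2|}{|E_1|+|E_2|}\geq c_1|B|
$$
for some $c_1=c_1(n,\sigma)\in(0,1]$. Since $2t\leq s$, the integral over $B$ of the last two terms of $F$ is at most $e_u(x,s)|B|\leq\varepsilon|B|$. With the choice $\varepsilon=c_1/2$ we get
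$$
\fint_{\frac14B}|dw\wedge\alpha_u|\,dv\geq\frac{c_1}{2}.
$$
Moreover $\fint_B|\nabla^2u_a|^2dv\leq s^{-2}$, because $e_u(x,s)\leq1$. In view of \eqref{w}, Lemma \ref{localize} applies to $(w,u_1,\dots,u_m)$ and completes the proof.
\end{proof}

\section{A few examples}\label{few}

Before turning to upper bounds, we show which terms they have to contain. Let $\mathbb S^k_\varepsilon$ be the round sphere of radius $\varepsilon$, and let $\mathbb T^l=(\R/2\pi\mathbb Z)^l$. It is well known that shrinking a spherical factor produces large eigenvalues on forms, see e.g.\ \cite[\S\,1]{lott}. We need this fact uniformly in $j$.

\begin{thm}\label{examples}
Let $2\leq p\leq\frac{n+1}2$ and $0<\varepsilon\leq1$. The manifold $M=\mathbb S^{n-p+1}_\varepsilon\times\mathbb T^{p-1}$ has non-negative sectional curvature, and for all $j$
$$
\lambda_{j,p}\geq c\left(\frac j{|M|}\right)^{\frac2n}+c\left(\frac{D^{p-1}}{|M|}\right)^{\frac2{n-p+1}}.
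$$
If $p\leq\frac n2$, the same inequality holds for $\eta_{j,p}$.
\end{thm}

\begin{proof}
Let $k=n-p+1\geq p$. Up to dimensional factors, $|M|$ equals $\varepsilon^k$ and $D$ equals $1$. So the second term is comparable to $\varepsilon^{-2}$.

There is a Hilbert basis of eigenforms $\alpha_1\wedge\alpha_2$ of degree $p$, where $\alpha_1$ and $\alpha_2$ are eigenforms on the sphere and on the torus, and the eigenvalues add. The degree of $\alpha_1$ is positive, since the torus has dimension $p-1$. Hence $\alpha_1$ can be harmonic only if $k=p$, $\alpha_1$ is a multiple of the volume form and $\alpha_2$ is a function. In that case $\alpha_1\wedge\alpha_2$ is coclosed, and thus orthogonal to the exact forms. All the other elements of the basis have eigenvalue at least $c\varepsilon^{-2}$. Therefore $\lambda_{1,p}\geq c\varepsilon^{-2}$.

By Weyl's law on $\mathbb S^k_1$ and on $\mathbb T^{p-1}$, the number of eigenvalues of $M$ not exceeding $\lambda$ is at most $C(1+\varepsilon^2\lambda)^{k/2}(1+\lambda)^{(p-1)/2}$. For $\lambda=\lambda_{j,p}\geq c\varepsilon^{-2}$ this gives $j\leq C\varepsilon^k\lambda_{j,p}^{n/2}$, which is the remaining inequality.

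The rough Laplacian splits in the same way. If $p\leq n/2$, the degree of $\alpha_1$ lies strictly between $0$ and $k$. The sphere has no non-zero parallel forms in these degrees, so the same argument applies.
\end{proof}

\begin{rem}\label{rem_dirac}
Consider $M=\mathbb S^1_\varepsilon\times\mathbb T^{n-1}$, $0<\varepsilon\leq1$, with the spin structure which is antiperiodic along the first factor and periodic along the others. The square of the Dirac operator has eigenvalues $\varepsilon^{-2}(l+\frac12)^2+|z|^2$, each pair $(l,z)\in\mathbb Z\times\mathbb Z^{n-1}$ being counted $2^{[n/2]}$ times. As above, the $j$-th eigenvalue is at least $c(j/|M|)^{2/n}+c(D^{n-1}/|M|)^2$.
\end{rem}

\begin{rem}\label{rem_hyp}
There are closed hyperbolic surfaces $\Sigma$ of arbitrarily large area whose first positive eigenvalue is bounded away from zero, see e.g.\ \cite{brooks}. Choose $\varepsilon$ so that $M=\mathbb S^3_\varepsilon\times\Sigma$ has volume one. Then $\Ric\geq-1$, all the $\lambda_{1,p}$ are bounded away from zero, and $\lambda_{1,3}\geq c\varepsilon^{-2}$ is arbitrarily large. Thus \eqref{intro_product} cannot be extended to $\kappa>0$ by just adding a multiple of $\kappa^2$.
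\end{rem}

\section{Upper estimates for eigenvalues}\label{bounds}

\subsection{Decomposition by balls of given rank}

By Lemma \ref{rayleigh}, our task is to find many disjoint balls of a given rank. We first fix the parameter $\delta$. Let $\delta_0=1$, and for $0\leq m\leq n-1$ let $\delta_{m+1}$ be the constant of Theorem \ref{raise} corresponding to $\delta=\delta_m$. Let $\delta_*$ be the smallest of the constants of Theorem \ref{subdivide} corresponding to $\delta_1,\dots,\delta_n$. All these numbers depend only on $n$.

For a bounded open set $U\subset M$ and $r>0$, we denote by $N_m(U,r)$ the largest number of pairwise disjoint $(m,\delta_*)$-balls of radius $r$ contained in $U$. It is zero if $\kappa r>1$. It is non-increasing in $m$, and $\sum_iN_m(U_i,r)\leq N_m(U,r)$ for pairwise disjoint sets $U_i\subset U$.

\begin{thm}\label{decomposition}
Let $B$ be an admissible ball. Then for all $r_1,\dots,r_n>0$
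\begin{equation}\label{dec}
|B|\leq C\left(r_1\cdots r_n+\sum_{m=1}^nN_m(B,r_m)\,r_m^m\,r_{m+1}\cdots r_n\right).
\end{equation}
\end{thm}

\begin{proof}
For $0\leq m\leq n$ we set
$$
P_m=r_{m+1}\cdots r_n,\qquad S_m(U)=\sum_{q=m+1}^nN_q(U,r_q)\,r_q^qP_q,
$$
so that $P_n=1$ and $S_n=0$. We show by downward induction on $m$ that every $(m,\delta_m)$-ball $B$ of radius $\rho$ satisfies
\begin{equation}\label{induction}
|B|\leq C\left(\rho^mP_m+S_m(B)\right).
\end{equation}
For $m=n$ this is \eqref{bg}, and for $m=0$ it is \eqref{dec}.

Let $m<n$ and assume \eqref{induction} for $m+1$. Let $B$ be an $(m,\delta_m)$-ball of radius $\rho$, and let $B_i=B(x_i,s_i)\subset B$ be the $(m+1,\delta_{m+1})$-balls given by Theorem \ref{raise}. For each $i$ we have
$$
s_i^{m+1}\leq C\left(s_i^m\,r_{m+1}+N_{m+1}(B_i,r_{m+1})\,r_{m+1}^{m+1}\right).
$$
Indeed, if $r_{m+1}>\delta_*s_i$ the first term on the right suffices. Otherwise the second term suffices, by Theorem \ref{subdivide}. Combining this with the inductive assumption, we get
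$$
|B_i|\leq C\left(s_i^{m+1}P_{m+1}+S_{m+1}(B_i)\right)\leq C\left(s_i^mP_m+S_m(B_i)\right).
$$
We sum over $i$. By \eqref{raise_ineq}, and since the $B_i$ are pairwise disjoint,
$$
|B|\leq C\sum_i|B_i|\leq C\left(P_m\sum_is_i^m+\sum_iS_m(B_i)\right)\leq C\left(\rho^mP_m+S_m(B)\right).
$$
The induction has $n$ steps, so the final constant depends only on $n$.
\end{proof}

\begin{cor}\label{global}
Let $M$ be closed and covered by $N$ balls of radius $R$, with $\kappa R\leq1$. Then for all $r_1,\dots,r_n>0$
\begin{equation}\label{global1}
|M|\leq C\left(Nr_1\cdots r_n+\sum_{m=1}^nN_m(M,r_m)\,r_m^m\,r_{m+1}\cdots r_n\right).
\end{equation}
In particular, for all $1\leq p\leq n$ and $r>0$,
\begin{equation}\label{global2}
|M|\leq C\left(NR^{p-1}r^{n-p+1}+N_p(M,r)\,r^n\right).
\end{equation}
\end{cor}

\begin{proof}
Let $\{B_i\}$ be a maximal pairwise disjoint subfamily of the covering. The balls $3B_i$ cover $M$, so $|M|\leq C\sum_i|B_i|$. Summing \eqref{dec} over $i$ we obtain \eqref{global1}.

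To prove \eqref{global2}, take $r_m=R$ for $m<p$ and $r_m=r$ for $m\geq p$. Every ball of radius $R$ contains the center of a ball of the covering. Hence $N_m(M,R)\leq N$, and each term with $m<p$ is at most $NR^{p-1}r^{n-p+1}$. Each term with $m\geq p$ equals $N_m(M,r)r^n$, which is at most $N_p(M,r)r^n$.
\end{proof}

\subsection{A general estimate}

We can now prove the main result of the paper.

\begin{thm}\label{main}
Let $(M,g)$ be a closed connected $n$-dimensional Riemannian manifold with $\Ric\geq-(n-1)\kappa^2$, $\kappa\geq0$. Assume that $M$ is covered by $N$ balls of radius $R$, with $\kappa R\leq1$. Then
\begin{equation}\label{main_ineq}
\max\{\lambda_{j,p},\eta_{j,p}\}\leq A_n\left(\frac j{|M|}\right)^{\frac2n}+B_n\left(\frac{NR^{p-1}}{|M|}\right)^{\frac2{n-p+1}}
\end{equation}
for all $j\geq1$ and $1\leq p\leq n$, with $A_n,B_n$ depending only on $n$.
\end{thm}

\begin{proof}
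Define $r_p>0$ by
\begin{equation}\label{rp}
\Lambda_{j,p}=\frac{2n^3}{\delta_*^2\,r_p^2}.
\end{equation}
By Lemma \ref{rayleigh} we have $N_p(M,r_p)<j$. Hence \eqref{global2} gives
$$
|M|\leq C\left(NR^{p-1}r_p^{n-p+1}+j\,r_p^n\right).
$$
One of the two terms in parentheses is at least $|M|/(2C)$. Accordingly,
$$
\frac1{r_p^2}\leq C\left(\frac{NR^{p-1}}{|M|}\right)^{\frac2{n-p+1}}\qquad{\rm or}\qquad\frac1{r_p^2}\leq C\left(\frac j{|M|}\right)^{\frac2n}.
$$
In both cases \eqref{main_ineq} follows from \eqref{rp}.
\end{proof}

\begin{cor}\label{cor_diam}
Let $(M,g)$ be a closed connected $n$-dimensional Riemannian manifold with $\Ric\geq-(n-1)\kappa^2$, $\kappa\geq0$, and diameter $D$. Then, for all $j\geq1$ and $1\leq p\leq n$:
\begin{enumerate}[i)]
\item we have
$$
\max\{\lambda_{j,p},\eta_{j,p}\}\leq A_n\left(\frac j{|M|}\right)^{\frac2n}+B_n\left(\frac{e^{(n-1)\kappa D}D^{p-1}}{|M|}\right)^{\frac2{n-p+1}};
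$$
\item if $\kappa R\leq1$ and $|B(x,R)|\geq vR^n>0$ for all $x\in M$, then
$$
\max\{\lambda_{j,p},\eta_{j,p}\}\leq A_n\left(\frac j{|M|}\right)^{\frac2n}+\frac{B_n}{R^2}\,v^{-\frac2{n-p+1}}.
$$
\end{enumerate}
\end{cor}

\begin{proof}
Take a maximal family of points $x_1,\dots,x_N$ with mutual distances at least $R$. The balls $B(x_i,R)$ cover $M$ and the balls $B(x_i,R/2)$ are pairwise disjoint. In case ii), \eqref{bg} gives $N\leq C|M|/(vR^n)$. In case i) we choose $R=\min\{D,1/\kappa\}$, with $R=D$ if $\kappa=0$. The Bishop--Gromov theorem then gives $|M|\leq Ce^{(n-1)\kappa D}|B(x_i,R/2)|$, so $N\leq Ce^{(n-1)\kappa D}$. It remains to apply Theorem \ref{main}.
\end{proof}

\begin{rem}\label{rem_sharp}
If $M$ is orientable, the operator $*d^*$ gives $\lambda_{j,p}=\lambda_{j,n-p+1}$. Hence, if moreover $\Ric\geq0$ and $q=\min\{p,n-p+1\}$,
$$
\lambda_{j,p}\leq A_n\left(\frac j{|M|}\right)^{\frac2n}+B_n\left(\frac{D^{q-1}}{|M|}\right)^{\frac2{n-q+1}}.
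$$
For $q=1$ the first term absorbs the second one, and we recover \eqref{buser} with $\kappa=0$. For $q\geq2$, Theorem \ref{examples} shows that the right-hand side is attained up to a dimensional factor, for every $j$ and every sufficiently small value of $|M|/D^n$. We make no claim of optimality for the dependence on $\kappa D$. In degree one, \eqref{buser} is better in this respect.
\end{rem}

\subsection{The product over all degrees and manifolds with $\Ric\geq0$}

In the previous subsection the radii $r_m$ took only two values. Adapting each of them to the corresponding degree, we obtain an inequality in which the radius $R$ does not appear.

\begin{thm}\label{product}
Under the assumptions of Theorem \ref{main}, the numbers \eqref{Lambda} satisfy, for all $j\geq1$,
$$
\left(\Lambda_{j,1}\Lambda_{j,2}\cdots\Lambda_{j,n}\right)^{\frac1n}\leq A_n\left(\frac{j+N-1}{|M|}\right)^{\frac2n}.
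$$
In particular, every closed connected manifold with $\Ric\geq0$ satisfies
$$
\left(\prod_{p=1}^n\lambda_{j,p}\right)^{\frac1n}\leq A_n\left(\frac j{|M|}\right)^{\frac2n}\qquad{\rm and}\qquad\left(\prod_{p=1}^n\eta_{j,p}\right)^{\frac1n}\leq A_n\left(\frac j{|M|}\right)^{\frac2n}.
$$
\end{thm}

\begin{proof}
Let $r_1,\dots,r_n$ be defined by \eqref{rp}, so that $N_m(M,r_m)\leq j-1$ for all $m$. Since $\Lambda_{j,p}$ is non-decreasing in $p$, we have $r_1\geq\cdots\geq r_n$, and thus $r_m^m\leq r_1\cdots r_m$. Inequality \eqref{global1} becomes
$$
|M|\leq C\left(N+n(j-1)\right)r_1\cdots r_n ,
$$
which is the first statement. If $\kappa=0$ we can take $R=2D$ and $N=1$.
\end{proof}

By \eqref{weyl}, the dependence on $j$ and $|M|$ cannot be improved. By Remark \ref{rem_hyp}, the term containing $N$ cannot in general be replaced by a multiple of $\kappa^2$.

\subsection{Manifolds with an almost Euclidean factor}

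Under a lower bound on the sectional curvature, Lott \cite[Theorem 1.6]{lott} also proved an estimate of order $j^{2/m}$ in degrees $p\leq m$ which does not involve the volume. It assumes the existence of an $m$-strainer of definite size. Theorem \ref{subdivide} yields a counterpart for the Ricci curvature.

\begin{thm}\label{split}
There exist $\varepsilon_n,C_n>0$ with the following property. Let $(M,g)$ be closed and connected, with $\Ric\geq-(n-1)\kappa^2$. Let $1\leq m\leq n$ and $\kappa\rho\leq\varepsilon_n$. Assume that some ball $B(x,\rho/\varepsilon_n)$ is within pointed Gromov--Hausdorff distance $\varepsilon_n\rho$ of a ball of the same radius in $\R^m\times Z$, where $Z$ is a proper length space. Then for all $j\geq1$ and $1\leq p\leq m$
$$
\max\{\lambda_{j,p},\eta_{j,p}\}\leq C_n\frac{j^{\frac2m}}{\rho^2}.
$$
\end{thm}

\begin{proof}
Let $B=B(x,\rho)$. We use the following result of \cite{cc}, see also \cite[Lemma 1.21]{cn}. Given $\tau>0$, if $\varepsilon_n$ is small enough in terms of $n$ and $\tau$, there are harmonic functions $f_1,\dots,f_m$ on $B$ with $|\nabla f_a|\leq C_0$, $C_0=C_0(n)\geq1$, and
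$$
\fint_B\left(\sum_{a,b}|\langle\nabla f_a,\nabla f_b\rangle-\delta_{ab}|^2+\rho^2\sum_a|\nabla^2f_a|^2\right)dv\leq\tau .
$$
By \eqref{bg} and Chebyshev's inequality, we can fix $\tau=\tau(n)\leq1$ so that $J_f\geq\frac12$ on at least half of $\frac14B$. Lemma \ref{localize}, applied to $f/C_0$, shows that $B$ is an $(m,c)$-ball. By Theorem \ref{subdivide}, $B$ contains $j$ pairwise disjoint $(m,c')$-balls of radius $c'\rho j^{-1/m}$, for some $c'=c'(n)$. The conclusion follows from Lemma \ref{rayleigh}.
\end{proof}

\subsection{Spin manifolds}

In this last subsection $M$ is a closed spin manifold with Dirac operator $\mathcal D$. We denote by $0\leq\xi_1\leq\xi_2\leq\cdots$ the eigenvalues of $\mathcal D^2$. For upper bounds under assumptions on the sectional curvature, see \cite{bar}.

\begin{thm}\label{dirac}
Under the assumptions of Theorem \ref{main}, for every spin structure on $M$ and all $j\geq1$,
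$$
\xi_j\leq A_n\left(\frac j{|M|}\right)^{\frac2n}+B_n\left(\frac{NR^{n-1}}{|M|}\right)^2 .
$$
\end{thm}

By Remark \ref{rem_dirac}, both terms are optimal up to a dimensional factor when $\kappa=0$.

To build a test spinor we have to lift a frame to the spin structure, so the frame must be non-degenerate on a simply connected set. We obtain it from the canonical Reifenberg theorem of Cheeger, Jiang and Naber, which we state with their parameter $\epsilon$ equal to $\frac12$.

\begin{thm}[{\cite[Theorem 7.10]{cjn}}]\label{reifenberg}
There exists $\tau_n\in(0,1)$ with the following property. Assume that $\Ric\geq-(n-1)\tau_n$ and that $B(z,4)$ is within Gromov--Hausdorff distance $\tau_n$ of the ball of radius $4$ in $\R^n$. Then there is a harmonic map $u:B(z,1)\to\R^n$ which is a diffeomorphism onto its image and satisfies
$$
\tfrac12\,\dist(x,y)^{\frac32}\leq|u(x)-u(y)|\leq\tfrac32\,\dist(x,y),\qquad x,y\in B(z,1).
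$$
\end{thm}

\begin{lem}\label{spinor}
Every $(n,\delta_*)$-ball $B$ of radius $r$ in a spin manifold contains the support of a smooth spinor $\psi\ne0$ with $\int_M|\nabla\psi|^2dv\leq Cr^{-2}\int_M|\psi|^2dv$.
\end{lem}

\begin{proof}
{\bf Step 1 (an almost Euclidean ball).} By Theorem \ref{subdivide}, for all small $t$ the ball $B$ contains at least $c(r/t)^n$ pairwise disjoint balls of radius $t$. As $t\to0$ their volumes are asymptotically Euclidean, uniformly on $\overline B$. Hence $|B|\geq cr^n$.

We claim that $B$ contains a ball $B(z,4s)$, with $cr\leq s\leq\tau_nr$, which is within Gromov--Hausdorff distance $\tau_ns$ of the Euclidean ball of radius $4s$. If no constant $c=c(n)$ worked, we could rescale a sequence of counterexamples to $r=1$ and extract a non-collapsed Ricci limit space. In such a space the points with tangent cone $\R^n$ are dense \cite[Theorems 2.1 and 5.9]{cc1}. A sufficiently small ball around one of them, close to the base point, gives balls of a fixed radius with the required property along the sequence. This is a contradiction.

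We rescale so that $s=1$; then $\kappa\leq\tau_n$. It suffices to find $\psi$ supported in $B(z,1)$ with Rayleigh quotient at most $C$.

\noindent{\bf Step 2 (a frame).} Let $u$ be given by Theorem \ref{reifenberg}. We may assume that $u(z)=0$ and that $u$ preserves the orientation. Let $W\subset\R^n$ be the ball of radius $\frac1{16}$ around the origin. On $\partial B(z,\frac14)$ we have $|u|\geq\frac1{16}$. Hence $u(B(z,\frac14))\cap W$ is non-empty, open and closed in $W$, and so it equals $W$. Thus $U=u^{-1}(W)$ is contained in $B(z,\frac14)$ and is diffeomorphic to a ball. If $\phi$ is a cut-off function of $B(z,1)$, Bochner's formula for the harmonic functions $u_a$ gives
\begin{equation}\label{hess_harm}
\int_U|\nabla^2u_a|^2dv\leq\int_{B(z,1)}\left(\tfrac12\Delta\phi+(n-1)\kappa^2\phi\right)|\nabla u_a|^2dv\leq C .
\end{equation}

Let $e=(e_1,\dots,e_n)$ be the orthonormal frame on $U$ obtained from $V=(\nabla u_1,\dots,\nabla u_n)$ by the Gram--Schmidt process. Then $V=eT$, where $T$ is upper triangular, $|T|\leq C$ and $\det T=J_u>0$. In particular $|T^{-1}|\leq C/J_u$. Along a curve, we write $V$ and $e$ as matrices in a parallel orthonormal frame and differentiate:
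$$
e^{-1}V'T^{-1}=e^{-1}e'+T'T^{-1}.
$$
The first term on the right is skew-symmetric and the second one is upper triangular. So $e^{-1}e'$ is determined by the entries of the left-hand side below the diagonal. It follows that $|\nabla e_a|\leq Ch_u/J_u$.

\noindent{\bf Step 3 (the spinor).} Since $U$ is simply connected, $e$ lifts to the spin structure. Let $\psi_0$ be a unit spinor on $U$ with constant components in the lifted frame. The formula $\nabla_X\psi_0=\frac14\sum_{a,b}\langle\nabla_Xe_a,e_b\rangle\,e_a\cdot e_b\cdot\psi_0$ gives $|\nabla\psi_0|\leq Ch_u/J_u$. Fix a function $0\ne\zeta\in C_c^\infty(W)$, depending only on $n$, and set
$$
\psi=(\zeta\circ u)\,J_u\,\psi_0 .
$$
Since $J_u\leq C$ and $|\nabla J_u|\leq Ch_u$, we have $|\nabla\psi|\leq C(1+h_u)$ on $U$. Hence $\int_M|\nabla\psi|^2dv\leq C$, by \eqref{bg} and \eqref{hess_harm}. A change of variables gives $\int_M|\psi|\,dv=\int_W|\zeta|$. Since $|U|\leq C$, the Cauchy--Schwarz inequality yields $\int_M|\psi|^2dv\geq c$.
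\end{proof}

\begin{proof}[Proof of Theorem \ref{dirac}]
We have $|\mathcal D\psi|^2\leq n|\nabla\psi|^2$. By Lemma \ref{spinor} and the min-max principle, there is $C_1=C_1(n)$ such that $N_n(M,r)\geq j$ implies $\xi_j\leq C_1r^{-2}$. We may assume that $\xi_j>0$, and we choose $r$ with $r^2=2C_1/\xi_j$. Then $N_n(M,r)<j$, and \eqref{global2} with $p=n$ gives $|M|\leq C(NR^{n-1}r+jr^n)$. We conclude as in the proof of Theorem \ref{main}.
\end{proof}

Unlike the proofs of Theorems \ref{main} and \ref{product}, this proof uses a compactness argument.

\medskip
\noindent{\bf Open problem.} Prove Theorem \ref{dirac} with computable constants.

\end{document}
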